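# Hermitian Solutions of the Yang–Baxter Equation Come from Quantum Supergroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be any invertible Hermitian matrix that satisfies the braid relation. We show that its braid group representations have the same irreducible constituents as those of a Drinfeld–Jimbo R-matrix, taken in a finite-dimensional unitary module of a quantized Lie superalgebra. The multiplicities are given by a character formula. The superalgebra is built from simple Lie algebras, $gl(m|n)$ and $osp(2|2n)$. Nothing is assumed about the dimension, the eigenvalues, a classical limit or an antipode. If the quantum matrix algebra of $P$ has subexponential growth, then the two families of representations are unitarily equivalent.

## 1. Introduction

The non-skew constant solutions of the classical Yang–Baxter equation on a simple Lie algebra were classified by Belavin and Drinfeld [1], and they were quantized explicitly in [2]. For the quantum equation itself, a complete list is known in dimension two [3]. Frønsdal and Galindo [4] approached the classification in higher dimensions locally, by finding the first order deformations of the multiparameter R-matrix of $gl(N)$. Their method starts from a Lie algebra. It leaves open whether an R-matrix that is given without one must still have a Lie-theoretic origin.

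This paper answers the question for Hermitian matrices, real symmetric ones included, in all dimensions. Solutions are compared through the braid group representations that they generate, as in [5, 6]. We prove that every Hermitian solution comes from a quantum supergroup. The weights, the root vectors and the Dynkin diagram are all extracted from the braid relation.

The closest earlier result is that of Lechner, Pennig and Wood [5], who treat Hermitian solutions with $P^2=1$. For solutions with two eigenvalues one has the theory of Hecke symmetries [7]. In both cases the algebra generated by $P$ is a quotient of a known algebra, which is not so here. The characterizations of quantum groups in [8] assume either the fusion rules or a pointed Hopf algebra. Unitary solutions, a different class, are studied in [9]. The superalgebras that we meet are familiar from the theory of star representations [10].

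Several tools are borrowed. The use of Jucys–Murphy spectra and of extremal traces goes back to Vershik, Kerov and Okounkov [11]. Left inverses and the statistics operator come from [12], and were applied to R-matrices in [5, 9]. The passage to infinity is modelled on Poisson boundaries [13]. The extension of a braiding to relative commutants is known for unitary braidings [14]. We also use the duality theorem of Doplicher and Roberts [15].

## 2. Hermitian Solutions and Quantum Superalgebras

**Definition.** A **Hermitian solution** of dimension $N$ is an invertible operator $P=P^*$ on $V\otimes V$, $V=\mathbb C^N$, such that
$$P_1P_2P_1=P_2P_1P_2. \tag{2.1}$$
Here $P_j$ acts as $P$ on the factors $j,j+1$. We write $\rho_P$ for the resulting representation of the $n$-strand braid group on $V^{\otimes n}$.

**Definition.** A **Cartan datum** consists of a finite-dimensional real vector space $\Lambda$, a symmetric bilinear form $(\,,)$ on it, a linear function $\deg:\Lambda\to\mathbb R$, and finitely many simple roots $\alpha_i\in\Lambda$ of positive degree, each declared even or odd.

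The form may be degenerate, and the roots need not be independent. The deformation parameters are absorbed in the form, $q_i=e^{(\alpha_i,\alpha_i)/2}$.

Let $M$ be a finite-dimensional super vector space graded by weights in $\Lambda$. Brackets and tensor products of operators on $M$ follow the sign rule, and $\Pi$ is the graded flip. Let $k_\lambda$ act on the weight $\mu$ by $e^{(\lambda,\mu)/2}$, and let $\Omega$ act on the weight $(\mu,\nu)$ of $M\otimes M$ by $e^{(\mu,\nu)/2}$. Put $K_i=k_{\alpha_i}^2$. The generators $E_i,F_i$ have weights $\pm\alpha_i$ and the parity of $\alpha_i$, and satisfy
$$[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}), \tag{2.2}$$
$$\Delta(X)=X\otimes k_{\alpha_i}+k_{\alpha_i}^{-1}\otimes X,\qquad X=E_i,F_i. \tag{2.3}$$
The quantum superalgebra $U$ is obtained by dividing out the Serre relations. These are the radicals $I^\pm$ of the Drinfeld pairing between the free algebras on the $E_i$ and on the $F_i$. We use three standard facts, valid for any datum [16, 17].

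**(U1)** $I^+$ is spanned by multihomogeneous polynomials of degree at least two, and $[F_j,I^+]\subset I^+K_j+I^+K_j^{-1}$. The same holds for $I^-$ and $E_j$.

**(U2)** There is a series $\Theta=1+\sum x\otimes y$, with $x$ and $y$ nonconstant polynomials of equal multidegree in the $E_i$ and in the $F_i$, such that $R=\Omega\Theta\Omega$ satisfies $R\Delta=\Delta^{\rm op}R$ and $(\Delta\otimes1)R=R_{13}R_{23}$.

**(U3)** Let $\beta$ be an odd simple root with $(\beta,\beta)=0$. The **odd reflection** at $\beta$ replaces $\beta$ by $-\beta$, replaces each other simple root $\alpha$ with $(\alpha,\beta)\ne0$ by $\alpha+\beta$, of the opposite parity, and leaves the rest alone. The algebras of the two data are isomorphic, compatibly with weights. Thus a module for one is a module for the other.

By (U2), the operator $P_M=\Pi R$ on $M\otimes M$ satisfies (2.1).

**Definition.** A $U$-module $M$ is **unitary** if it is a Hilbert space, its homogeneous subspaces are orthogonal, and $F_i=\pm E_i^*$ for each $i$. A datum is **of compact type** if its parities and Gram matrix are those of a system of simple roots of a direct sum of simple Lie algebras and superalgebras $gl(m|n)$, $osp(2|2n)$. Each summand may carry any nonzero real multiple of its standard form.

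**Theorem 1.** *Let $P$ be a Hermitian solution of dimension $N$. There are a datum of compact type, a unitary module $M$ with $\dim M\le N$, and a positive definite operator $g$ on $M$, even and of weight zero, such that $g\otimes g$ commutes with $P_M$ and*
$$\operatorname{Tr}\rho_P(b)=\operatorname{Tr}\big(g^{\otimes n}\rho_{P_M}(b)\big) \tag{2.4}$$
*for every $n$ and every $n$-strand braid $b$. Conversely, $P_M$ is Hermitian for every unitary module $M$.*

Both sides of (2.4) are faithful traces on finite-dimensional $*$-algebras. Hence $\rho_P$ and $\rho_{P_M}$ have the same kernel in the group algebra and the same irreducible constituents. In particular, $P$ and $P_M$ have the same eigenvalues.

Let $\mathcal O(P)$ be the graded algebra generated by the entries of an $N$-by-$N$ matrix $T$, with relations $[P,T\otimes T]=0$.

**Theorem 2.** *Suppose that $\liminf(\dim\mathcal O(P)_n)^{1/n}=1$. Then $g=1$, $\dim M=N$, and $\rho_P$ is unitarily equivalent to $\rho_{P_M}$ for every $n$.*

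The multiparameter matrix of [4] is Hermitian when $a>0$ and $a|q^{ij}|^2=1$ for $i<j$, and it falls under Theorem 2. The operator $g$ is needed in general. For a Temperley–Lieb solution, a rank one perturbation of a scalar, one has $M=\mathbb C^2$ and $g={\rm diag}(t,t^{-1})$ with $t+t^{-1}=N$.

Sections 3 and 4 make $P$ triangular in a limit taken far along the braid. Section 5 determines its diagonal part, and Section 6 returns to finite matrices. Section 7 finds the generators of $U$, and Section 8 finds the diagram. Section 9 completes the proofs.

## 3. A Bound on Branching

Let $A_n$ be the set of operators $x$ on $V^{\otimes n}$ such that both $x$ and $x^*$ satisfy
$$P_1\cdots P_n\,(x\otimes1)=(1\otimes x)\,P_1\cdots P_n. \tag{3.1}$$
This is a $*$-algebra containing $P_1,\dots,P_{n-1}$. We embed it in $A_{n+1}$ by $x\mapsto x\otimes 1$. Let $\tau$ be the normalized matrix trace.

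**Lemma 1.** *Let $p\in A_n$ be a minimal projection. Every nonzero projection in $pA_{n+m}p$ has trace at least $N^{-2m}\tau(p)$. Hence $\dim pA_{n+m}p\le N^{4m}$.*

**Proof.** Let $f\in A_{n+1}$ be a projection with range $Z$. Let $Z'\subset V^{\otimes n}$ be the smallest subspace with $Z\subset Z'\otimes V$, and let $f'$ project on $Z'$. Then $\dim Z'\le N\dim Z$, so $\tau(f')\le N^2\tau(f)$.

We claim that $f'\in A_n$. Since $P_{n+1}$ preserves $Z'\otimes V\otimes V$,
$$V\otimes Z=P_1\cdots P_{n+1}(Z\otimes V)\subset\big(P_1\cdots P_n(Z'\otimes V)\big)\otimes V .$$
Thus $V\otimes Z'\subset P_1\cdots P_n(Z'\otimes V)$, with equality by dimension. The same argument applies to $P_1^{-1}\cdots P_n^{-1}$, which is the inverse of the adjoint of $P_1\cdots P_n$. Therefore $P_1\cdots P_n$ also matches the orthogonal complements of these two subspaces, and $f'$ satisfies (3.1).

Apply $f\mapsto f'$ $m$ times to a nonzero projection in $pA_{n+m}p$. The result is a nonzero projection of $A_n$ below $p$, so it is $p$. ∎

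The Jucys–Murphy elements are
$$L_1=1,\qquad L_{j+1}=P_jL_jP_j. \tag{3.2}$$
They are positive definite, and $L_j\in A_j$ commutes with $A_{j-1}$ by (3.1). In particular they commute with each other, and $L_jL_{j+1}$ commutes with $P_j$.

## 4. The Braid Relation at Infinity

We now sort the eigenvalues of the $L_j$ by order of magnitude. The resulting classes will be called **colours**.

**Theorem 3.** *There are a factor $\mathcal B$ with a faithful normal tracial state $\tau$, a trace preserving $*$-endomorphism $\sigma$, and a finite set $S\subset\mathbb R$ with the following properties. The factor is generated by invertible Hermitian elements $P_j=\sigma^{j-1}(P_1)$ and projections $e_j(s)=\sigma^{j-1}(e_1(s))$, with $\sum_{s\in S}e_1(s)=1$. Let $B_m$ be generated by the $P_j$, $j<m$, and the $e_j(s)$, $j\le m$.*

*(a) The $P_j$ represent the braid groups, with character $\tau(b)=N^{-n}\operatorname{Tr}\rho_P(b)$.*

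*(b) $\dim B_m\le N^{4m}$, and $B_m$ commutes with $\sigma^m(\mathcal B)$.*

*(c) $P_1$ conserves the sum of the first two colours. The elements*
$$Q_j=\sum_s e_j(s)P_je_{j+1}(s) \tag{4.1}$$
*are Hermitian and invertible, $Q_1^{-1}P_1-1$ strictly raises the first colour, and*
$$Q_1\cdots Q_m\,x=\sigma(x)\,Q_1\cdots Q_m,\qquad x\in B_m. \tag{4.2}$$

*(d) Put $J_1=1$ and $J_{j+1}=Q_jJ_jQ_j$. There is a constant $c$ such that, for all $j$ and $s$,*
$$\big\|(\log J_j-\log J_{j+1})\,e_j(s)e_{j+1}(s)\big\|\le c. \tag{4.3}$$

**Proof.** (1) *The limit.* Call an integer $k$ **attained** if, for every $c$, some $k$ consecutive elements $L_{n+1},\dots,L_{n+k}$ have a common eigenvector whose eigenvalues have logarithms at mutual distances greater than $c$. The integer $1$ is attained.

Fix an attained $k$. For $c=\ell=1,2,\dots$ choose such an $n_\ell$, and a minimal projection $p_\ell\in A_{n_\ell}$ that does not annihilate the eigenvector. Fix a free ultrafilter on the indices $\ell$, and let $C_m$ be the ultraproduct of the algebras $p_\ell A_{n_\ell+m}p_\ell$. By Lemma 1, $\dim C_m\le N^{4m}$, and the limit $\tau$ of the normalized traces is faithful. The elements $P_{n_\ell+j}$ define $P_j\in C_{j+1}$, which commutes with $C_{j-1}$. Property (a) holds.

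Let $\Gamma$ be the ordered vector space of real sequences, modulo those bounded along the ultrafilter. On the range of $p_\ell$, the operator $\log L_{n_\ell+j}$ has at most $N^{2j}$ eigenvalues. Listed in increasing order, they define finitely many elements of $\Gamma$. Adding the spectral projections that belong to the class $s\in\Gamma$ gives a projection $e_j(s)\in C_j$, which commutes with $C_{j-1}$. Since $P_j$ commutes with $L_jL_{j+1}$, it conserves the sum of the colours at $j$ and $j+1$.

(2) *Triangularity.* Write (3.2) as
$$L_jP_j=P_j^{-1}L_{j+1}. \tag{4.4}$$
Take the block of this equation between colour $t$ at $j$, on the left, and colour $s$ at $j+1$, on the right. The norms of $P^{\pm1}$ do not depend on $\ell$. If $s\neq t$, the ratio of the eigenvalues of $L_j$ and $L_{j+1}$ on these blocks tends to $0$ or $\infty$. In the limit,
$$e_j(t)P_je_{j+1}(s)=0\quad(t>s),\qquad e_j(t)P_j^{-1}e_{j+1}(s)=0\quad(t<s). \tag{4.5}$$
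The first relation and the adjoint of the second say that $P_j$ and its inverse are triangular in the same direction. Hence the diagonal part $Q_j$ is invertible, with inverse $\sum_s e_{j+1}(s)P_j^{-1}e_j(s)$.

Conservation of the sum shows that $Q_j=Q_j^*$, that $Q_j$ interchanges the colours at $j$ and $j+1$, and that $Q_j^{-1}P_j-1$ strictly raises the colour at $j$. In particular the same colours occur at every position, and there are at most $N^2$ of them.

By construction $e_1(s_1)\cdots e_k(s_k)\ne0$ for some distinct $s_1,\dots,s_k$. So $k\le N^2$. **From now on $k$ is the largest attained integer.**

In $P_jP_{j+1}P_j=P_{j+1}P_jP_{j+1}$, keep the blocks where the incoming colour at $j+2$ equals the outgoing colour at $j$. By (4.5) this gives
$$Q_jQ_{j+1}P_j=P_{j+1}Q_jQ_{j+1}.$$
Thus conjugation by $Q_1\cdots Q_m$ raises the index of every generator of $B_m$. This defines $\sigma$ and proves (4.2). The map $\sigma$ preserves adjoints, since the generators are Hermitian, and it preserves every trace.

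(3) *The choice of trace.* The matrix trace is extremal on the algebra generated by the $P_j$. Indeed, for $z$ central in the weak closure and $x$ a braid,
$$\tau(zx)=\tau(z\sigma^h(x))\longrightarrow\tau(z)\tau(x)\qquad(h\to\infty), \tag{4.6}$$
so $z$ is a scalar. The tracial states of $\bigcup C_m$ that satisfy (a) therefore form a closed face. By the Krein–Milman theorem, this face contains an extremal trace that is positive on $e_1(s_1)\cdots e_k(s_k)$. Call it $\tau$ from now on, pass to the factor that it defines, and discard the colours that become zero.

The elements $\sigma^h(y)$, $y\in B_n$, eventually commute with each $C_m$. They therefore tend weakly to $\tau(y)$. For $h\ge m$ they are conjugate to one another by products of the $Q_j$ with $j>m$, and these commute with $C_m$. Hence
$$\tau(x\,\sigma^m(y))=\tau(x)\tau(y),\qquad x\in C_m. \tag{4.7}$$
Let $\mathcal B$ be the weak closure of $\bigcup B_m$. It is a factor, by (4.6). A linear function on the span of the colours, chosen to preserve their order, turns them into real numbers. This proves (a)–(c).

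(4) *The bound.* Choose a sequence $(s_\ell)$ representing each colour $s$ in $\Gamma$. Multiply $L_{n_\ell+j}$ by $e^{-s_\ell}$ on the colour $s$ and pass to the limit. We obtain a positive invertible $Y_j\in C_j$ that commutes with $C_{j-1}$ and with the colours. The diagonal blocks of (4.4) give $Y_{j+1}=Q_jY_jQ_j$.

Suppose that the analogue of (4.3) for the $Y_j$ fails. Then, for every $c$, there is a nonzero joint spectral projection $f\le e_j(s)e_{j+1}(s)$ on which $\log Y_j$ and $\log Y_{j+1}$ differ by more than $c$. Take $k-1$ distinct colours $t_i\ne s$. By (4.7),
$$f\,e_{j+2}(t_1)\cdots e_{j+k}(t_{k-1})\ne0.$$
For suitable $\ell$ this gives a common eigenvector of $k+1$ consecutive $L$'s, with logarithms at mutual distances greater than $c$. So $k+1$ is attained, a contradiction.

Finally, if $a^{-1}\le Y_1\le a$, then $a^{-1}J_j\le Y_j\le aJ_j$ for all $j$. The logarithm is operator monotone, so $\|\log Y_j-\log J_j\|\le\log a$. This proves (4.3). ∎

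## 5. The Diagonal Part

Let $H_m\supset B_m$ be the commutant of $\sigma^m(\mathcal B)$ in $\mathcal B$. For $x\in H_m$ put $x\otimes y=x\sigma^m(y)$. Since $\sigma^m(\mathcal B)$ is a factor,
$$\tau(x\otimes y)=\tau(x)\tau(y). \tag{5.1}$$
In particular, tensor products of nonzero elements are nonzero. Write $e(s_1,\dots,s_m)=e_1(s_1)\cdots e_m(s_m)$, and let $t^m$ stand for $m$ repetitions of $t$.

Let $\phi$ be the trace preserving expectation onto $\sigma(\mathcal B)$, followed by $\sigma^{-1}$. It maps $H_{m+1}$ to $H_m$ and satisfies $\phi(\sigma(x)y\sigma(x'))=x\phi(y)x'$. Also $\phi^m(xy)=\phi^m(yx)$ for $x\in H_m$.

By (4.2), the $Q_j$ satisfy the braid relation and interchange colours. The element $J_{m+1}=|Q_1\cdots Q_m|^2$ commutes with $B_m$ and with all colours.

**Lemma 2.** *Equation (4.2) holds for every $x\in H_m$.*

**Proof.** Let $y\in B_n$ commute with all the $e_n(s)$. On $e_n(s)e_{n+1}(s)$, conjugating $y$ by $J_n^{1/2}$ is the same as conjugating it by $(J_nJ_{n+1}^{-1})^{1/2}$. By (4.3) and (5.1) it follows that $\|J_n^{1/2}yJ_n^{-1/2}\|_2\le e^c\|y\|_2$. The operator $G=Q_1\cdots Q_{n-1}$ is a unitary times $J_n^{1/2}$, so
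$$\|GyG^{-1}\|_2\le e^c\|y\|_2 .$$
Let $x_n$ be the expectation of $x$ onto $B_n$, for $n>m$. It commutes with $e_n(s)$ and with $Q_{m+1},\dots,Q_{n-1}$. Taking $y=x_n-x_{n-1}$ gives
$$\big\|Q_1\cdots Q_m\,x_n\,(Q_1\cdots Q_m)^{-1}-\sigma(x_{n-1})\big\|_2\le e^c\|x_n-x_{n-1}\|_2 .$$
Now let $n\to\infty$. ∎

**Lemma 3.** *The spectrum of $\log J_{m+1}$ on $e(t^m,s)$ has diameter bounded independently of $m$.*

**Proof.** Let $p\le e(s,t^m)$ be a minimal projection of $B_{m+1}$. The projections $e(s,t^m)$ and $e(t^m,s)$ are conjugate in $B_{m+1}$. So $p$ is unitarily equivalent there to a subprojection of $e(t^m,s)$ on which $\log J_{m+1}$ is a constant $a$. As $J_{m+2}$ commutes with $B_{m+1}$, (4.3) places the spectrum of $\log J_{m+2}$ on $p\otimes e(s)$ in $[a-c,a+c]$.

Thus the $Q$-braid that takes one strand of colour $s$ across the block $p$ multiplies squared lengths by $e^{a+O(1)}$. Its adjoint, which crosses in the other direction, does the same. In the same way, a minimal $p'\le e(t,s^m)$ determines a number $a'$ for crossings with a strand of colour $t$.

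Consider the positive $Q$-braid that exchanges the two blocks of $p\otimes p'\neq0$. It takes $m$ strands of colour $s$ across $p$, and one more strand that contributes a factor $e^{O(m)}$. So it multiplies squared lengths by $e^{ma+O(m)}$. It also takes $m$ strands of colour $t$, and one more, across $p'$, so the factor is $e^{ma'+O(m)}$. Hence $a-a'=O(1)$, uniformly in $m,p,p'$.

Fix $p'$ and vary $p$. The spectrum of $\log J_{m+2}$ on $e(s,t^m,s)$ then has bounded diameter. Finally, $J_{m+2}$ lies between two fixed positive multiples of $\sigma(J_{m+1})$. ∎

**Theorem 4.** *On $e(t,s)$ the operator $Q_1^2$ is a scalar $b(t,s)^2$, with $b(t,s)=b(s,t)>0$.*

**Proof.** Put $\eta=\phi(e_1(t)Q_1^2)\in H_1$. It is positive and commutes with the colours. By Lemma 2,
$$\phi(e_1(t)J_{m+1})=Q_{m-1}\cdots Q_1\,\eta\,Q_1\cdots Q_{m-1}=J_m\,\sigma^{m-1}(\eta).$$
Iteration gives $\phi^m(e(t^m)J_{m+1})=\eta^m$. Let $\langle\,\cdot\,\rangle_m$ be the normalized trace on $e(t^m,s)$. Jensen's inequality yields $\langle J_{m+1}\rangle_m\ge\langle Q_1^2\rangle_1^m$.

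The same computation for $Q^{-1}$ yields $\langle J_{m+1}^{-1}\rangle_m\ge\langle Q_1^{-2}\rangle_1^m$. The product of the two left sides is bounded, by Lemma 3. Therefore
$$\langle Q_1^2\rangle_1\langle Q_1^{-2}\rangle_1\le1 .$$
This is the case of equality in the Cauchy–Schwarz inequality, so $Q_1^2$ is a scalar on $e(t,s)$. The symmetry of $b$ holds because $Q_1$ interchanges the colours. ∎

## 6. The Triangular Form

**Definition.** Let $M$ be a finite-dimensional super Hilbert space, orthogonally graded by weights that span a space $\Lambda$ with form and degree. A Hermitian solution on $M$ is **triangular** if it is even and equals
$$\Pi\,\Omega\Theta\Omega,\qquad \Theta=1+\sum_{\deg\gamma>0}\Theta_\gamma, \tag{6.1}$$
where $\Theta_\gamma$ has weight $(\gamma,-\gamma)$.

**Theorem 5.** *For every Hermitian solution $P$ there is a triangular solution $P'$ such that (2.4) holds with $P'$ in place of $P_M$. Here $g$ is positive definite, even and of weight zero, and $g\otimes g$ commutes with $P'$.*

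**Proof.** (1) *A symmetry.* By Theorem 4, the operators $u_j=Q_j|Q_j|^{-1}$ define unitary representations $\pi\mapsto u_\pi$ of the symmetric groups. By Lemma 2, $J_{m+1}$ commutes with $H_m$. So (4.2) holds on $H_m$ with $u$ in place of $Q$.

If $H_m$ contains $n$ nonzero orthogonal projections $f_i$, then the $n!$ block permutations carry $f_1\otimes\cdots\otimes f_n$ to mutually orthogonal projections. They are therefore linearly independent in $B_{mn}$, and $n!\le N^{4mn}$. This bounds $n$, so $H_m$ is finite-dimensional.

(2) *The statistics operator.* Put $D=\phi(u_1)\in H_1$, a Hermitian element. Let $f$ project on its kernel. Then $\phi((f\otimes f)u_1)=fDf=0$. Every permutation $\pi\ne1$ is conjugate to a word containing the first transposition exactly once, so $\tau(f^{\otimes n}u_\pi)=0$. If $f\neq0$, the $u_\pi$ are linearly independent for every $n$, contrary to $\dim B_n\le N^{4n}$. Hence $D$ is invertible.

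Let $w$ be the product of the transpositions $(j,m+j)$, $j\le m$. Applying $\phi$ $m$ times gives $\phi^m(u_w)=D^{\otimes m}$. For $x\in H_m$,
$$x\,\phi^m(u_w)=\phi^m(u_wx)=\phi^m(xu_w)=\phi^m(u_w)\,x .$$
Write $D=\varepsilon h$ with $h=|D|$. Then $\varepsilon^{\otimes m}$ and $h^{\otimes m}$ are central in $H_m$. Regard $\varepsilon$ as a parity, and let $u'$ be $u$ with its sign changed where both factors are odd. This is another symmetry satisfying (4.2) on all the $H_m$, and $\phi(u_1')=h$.

(3) *Duality.* The $H_m$ are the endomorphism algebras of a symmetric tensor category with objects $X^{\otimes m}$, symmetry $u'$, and no morphisms between different powers. Define ${\rm tr}(x)=\phi(h^{-1}x)$. We have
$${\rm tr}(u_1')=1,\qquad {\rm tr}(\sigma(x)y\sigma(x'))=x\,{\rm tr}(y)\,x',\qquad {\rm tr}^m(zy)={\rm tr}^m(yz)\quad(z\in H_m).$$
These identities make the category traced. By [18], a traced symmetric category embeds fully in a rigid symmetric one, in which the given trace is the categorical trace. The morphisms $X^{a}\otimes\bar X^{b}\to X^{a'}\otimes\bar X^{b'}$ are the morphisms $X^{a+b'}\to X^{a'+b}$ with legs bent.

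The involution extends to these morphisms. Bending legs does not change the closed diagram for the trace of $x^*x$, whose value is $\tau((h^{-1})^{\otimes m}x^*x)$. Hence the involution is positive. The morphism spaces are finite-dimensional and $H_0=\mathbb C$. After adjoining sums and subobjects we have a rigid symmetric $C^*$-tensor category with simple unit ([19], Section 2). Its statistics is even, since ${\rm tr}(u_1')=1$.

By the Doplicher–Roberts theorem [15], such a category is the category of unitary representations of a compact group. So there is a finite-dimensional Hilbert space $M$, with $*$-representations of $H_m$ on $M^{\otimes m}$ compatible with $\otimes$, in which $u'$ is the flip and ${\rm tr}$ is the ordinary partial trace. Grade $M$ by $\varepsilon$, so that $u_1=\Pi$. Let $P'$ be the image of $P_1$. Since $\tau(x)=\operatorname{Tr}(h^{\otimes n}x)$ on $H_n$, Theorem 3(a) gives (2.4) with $g=Nh$.

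(4) *Weights.* Give the range of $e_1(s)$ the weight
$$\mu_s=\big(s,(\log b(s,t))_{t\in S}\big)\in\mathbb R\times\mathbb R^S .$$
On the span $\Lambda$ of these vectors put $\deg\mu_s=s$ and $(\mu_s,\mu_t)=\log b(s,t)$. The form is well defined because $b$ is symmetric. The operator $P_1$ conserves the total weight, since it conserves the sum of colours and commutes with $J_3$. Now $Q_1=\Pi\Omega^2$, and Theorem 3(c) gives (6.1). ∎

## 7. Root Vectors

Operators on $M$ are taken homogeneous in weight and parity. We shall use the following observation repeatedly:
$$\deg x\ne0\ \text{ and }\ [x,x^*]=0\quad\Longrightarrow\quad x=0. \tag{7.1}$$
For even $x$ it says that a normal nilpotent matrix vanishes. For odd $x$ the bracket is $xx^*+x^*x$. The **slices** of $\sum x_a\otimes y_a$, with the $y_a$ linearly independent, are the linear combinations of the $x_a$.

An operator (6.1) commutes with $\Delta(E_i)$ and $\Delta(F_i)$ if and only if
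$$[1\otimes E_i,\Theta]=\Theta(E_i\otimes K_i)-(E_i\otimes K_i^{-1})\Theta, \tag{7.2}$$
$$[F_i\otimes1,\Theta]=\Theta(K_i^{-1}\otimes F_i)-(K_i\otimes F_i)\Theta. \tag{7.3}$$
Suppose that two series satisfy (7.3). Take a nonzero component of their difference, of weight $(\alpha,-\alpha)$, with $\deg\alpha$ least. Comparing the terms of weight $-\alpha$ in the second factor shows that its slices $x$ satisfy
$$[F_i,x]=0\quad\text{for all } i. \tag{7.4}$$

This already proves the converse in Theorem 1. For unitary $M$, the adjoint of $P_M$ is (6.1) with $\Theta_{21}^*$ in place of $\Theta$, and it also commutes with the $\Delta(F_i)$. The lowest slices $x$ of $\Theta-\Theta_{21}^*$ are polynomials in the $E_i$ that satisfy (7.4). So $[x,x^*]=0$, and they vanish.

**Theorem 6.** *Every triangular solution $P'$ equals $P_M$ for some Cartan datum on $\Lambda$ and some unitary module structure on $M$, with all $K_i\ne1$.*

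**Proof.** (1) *Skew-primitive symmetries.* Write $P'=\Pi R$, with $R=\Omega\Theta\Omega$. Let $W(\mu,\nu)$ be the space of operators $x$ of weight $\mu$ such that $x\otimes k_\nu+k_\nu^{-1}\otimes x$ commutes with $P'$. This means
$$R\,(x\otimes k_\nu+k_\nu^{-1}\otimes x)=(k_\nu\otimes x+x\otimes k_\nu^{-1})\,R. \tag{7.5}$$
Clearly $W(\mu,\nu)^*=W(-\mu,\nu)$. For $x\ne0$, the terms of (7.5) of weight zero in the first factor give the following.

- If $\mu\ne0$ and $\deg\mu\ge0$, then $\Omega^2(k_\nu^{-1}\otimes x)=(k_\nu\otimes x)\Omega^2$. Hence $k_\nu=k_\mu$.
- If $\mu\ne0$ and $\deg\mu\le0$, then $k_\nu=k_{-\mu}$, by the first case applied to $x^*$.
- If $\mu=0$, then $x\otimes(k_\nu-k_\nu^{-1})=(k_\nu-k_\nu^{-1})\otimes x$.

Call $x\in W(\alpha,\alpha)$ a **root vector** if $\deg\alpha>0$ and $k_\alpha\ne1$. Let $x,y$ be root vectors of weights $\alpha,\beta$. In the bracket of the coproducts of $x$ and $y^*$ the cross terms cancel, so
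$$[x,y^*]\in W(\alpha-\beta,\alpha+\beta).$$
By the three cases above, $[x,y^*]=0$ if $\alpha\ne\beta$. If $\alpha=\beta$, then $[x,y^*]=\langle x,y\rangle(k_\alpha^2-k_\alpha^{-2})$ for a scalar $\langle x,y\rangle$. This Hermitian form pairs only equal parities, and by (7.1) it is definite on each.

Choose orthogonal bases with $\langle E_i,E_i\rangle=\pm1$, and put $F_i=\pm E_i^*$ with the same sign. Then (2.2) holds. The weights $\alpha_i$ of the $E_i$ define a Cartan datum.

(2) *Serre relations.* Suppose that some multihomogeneous $x\in I^+$ acts nontrivially, and take one of least degree. By (U1) it satisfies (7.4) on $M$. Then $[x,x^*]=0$, contrary to (7.1). The same applies to $I^-$. So $M$ is a unitary $U$-module. Let $\tilde R=\Omega\tilde\Theta\Omega$ be its R-matrix.

(3) *Comparison.* Suppose $\Theta\ne\tilde\Theta$. Take a nonzero component of the difference, of weight $(\alpha,-\alpha)$ with $\deg\alpha$ least. Let $x\ne0$ be the coefficient in it of a matrix unit of the second factor, from weight $\mu$ to weight $\mu-\alpha$. Then $x$ satisfies (7.4).

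The operator $P'_{12}$ commutes with $R_{13}R_{23}$ by the braid relation. It commutes with $\tilde R_{13}\tilde R_{23}=(\Delta\otimes1)\tilde R$ by the choice of the $E_i$. In the difference of the two products, take the coefficient of the same matrix unit in the third factor. By the minimality of $\deg\alpha$ it is
$$(k_{\mu-\alpha}\otimes k_{\mu-\alpha})\,(x\otimes k_\alpha+k_\alpha^{-1}\otimes x)\,(k_\mu\otimes k_\mu).$$
Hence $x\in W(\alpha,\alpha)$. If $k_\alpha\ne1$, then $x$ is a linear combination of the $E_i$, and (7.4) forces $x=0$.

If $k_\alpha=1$, let $\mathcal N$ be the algebra without unit generated by the slices of $\Theta-1$. It is concentrated in positive degrees. It contains every $E_i$, because (7.2) gives
$$[1\otimes E_i,\Theta_{\alpha_i}]=E_i\otimes(K_i-K_i^{-1}).$$
So it contains $x$. Now $x^*\otimes1+1\otimes x^*$ commutes with $P'$, $\Pi$ and $\Omega$, hence with $\Theta-1$. Therefore the bracket with $x^*$ preserves $\mathcal N$. But $[x^*,x]$ has degree zero, so it vanishes, and $x=0$ by (7.1).

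Both cases are impossible, so $\Theta=\tilde\Theta$. ∎

## 8. The Dynkin Diagrams

**Theorem 7.** *The datum of Theorem 6 is of compact type.*

**Proof.** By (U3), $M$ is a module for every datum obtained by odd reflections. Write $\alpha^2=(\alpha,\alpha)$, and call two simple roots neighbours if they are not orthogonal. Define the **charge** $z(\alpha)=\sum_\mu(\alpha,\mu)$, summed over the weights of $M$ with multiplicity.

(1) *Rank one.* Let $\alpha$ be a simple root, with generators $E,F,K$. If $\alpha$ is even and $\alpha^2=0$, then $K$ commutes with $E$ and $F$. The trace of (2.2) on each eigenspace of $K$ shows that $K=1$.

Suppose $\alpha^2\ne0$. A string of length $n$ with highest weight $\lambda$ can close only if
$$\sum_{j=0}^{n-1}(\pm1)^j\sinh\big((\lambda,\alpha)-j\alpha^2\big)=0,$$
where the sign is the parity of $\alpha$. For either sign this requires $2(\lambda,\alpha)=(n-1)\alpha^2$. So the weights of $M$ are invariant under the reflection in $\alpha$, and $z(\alpha)=0$.

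For an odd root of the original datum, $\pm(K-K^{-1})=EE^*+E^*E$ is positive semidefinite and nonzero. So $z(\alpha)\ne0$. Thus the original datum has the following property:

> Even simple roots have $\alpha^2\ne0$ and $z=0$. Odd simple roots have $\alpha^2=0$ and $z\ne0$.

The property survives the reflection at an odd root $\beta$. For an even neighbour $\alpha$, the odd root $\alpha+\beta$ has $z\ne0$, so it is isotropic. For an odd neighbour $\alpha$, the even root $\alpha+\beta$ has square $2(\alpha,\beta)\neq0$, so it has $z=0$. In every reflected datum we therefore have three rules.

**(A)** An even neighbour $\alpha$ of an odd $\beta$ satisfies $2(\alpha,\beta)=-\alpha^2$.

**(B)** Odd simple roots whose charges have the same sign are orthogonal.

**(C)** Two even neighbours $\alpha,\alpha'$ of an odd $\beta$ satisfy $(\alpha-\alpha')^2=0$.

Rule (C) is (B) applied to $\alpha+\beta$ and $\alpha'+\beta$. Every simple root that occurs has $K\ne1$, hence $E\ne0$. So all of them lie in the finite set of differences of weights.

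(2) *A distinguished datum.* Let $t$ increase from $0$, and follow the function $\deg+\,tz$. Simple roots on which it reaches zero are odd with $z<0$, so they are mutually orthogonal. Reflect at each of them. The function is then positive on all simple roots for slightly larger $t$. There are only finitely many critical values of $t$. We arrive at a datum whose simple roots lie in an open half-space and whose odd simple roots all have $z>0$.

For distinct even roots of this datum, $E_j\neq0$ commutes with $F_i$. So $E_j$ is a lowest weight vector for the adjoint action of $U_{q_i}(sl(2))$ on ${\rm End}(M)$, and $2(\alpha_i,\alpha_j)/\alpha_i^2$ is a nonpositive integer. The even reflections permute the weights of $M$. They therefore generate a finite group, which preserves a Euclidean structure on $\Lambda$.

In that structure the even simple roots have pairwise nonpositive products and lie in an open half-space. Hence they are linearly independent and form a Dynkin diagram of finite type. On each of its components the form $(\,,)$ is definite.

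(3) *The odd nodes.* Let $\beta$ be odd. By (B) its neighbours are even. By (C) they lie in different even components and have opposite squares. So there are at most two. If there are none, we have $gl(1|1)$. Otherwise let $\gamma_1$ be a neighbour, and let $\gamma'$ be the other one, if it exists.

Suppose that $\beta,\gamma_1,\dots,\gamma_r$ is a chain, that the $\gamma_i$ have equal squares, and that $\gamma_1,\dots,\gamma_{r-1}$ have no neighbours outside the chain. Put $\beta_j=\beta+\gamma_1+\cdots+\gamma_j$, with $\beta_0=\beta$. Reflect successively at $\beta_0,\dots,\beta_{r-1}$. The chain becomes
$$\gamma_1,\ \dots,\ \gamma_{r-1},\ -\beta_{r-1},\ \beta_r .$$
The root $\gamma'$ becomes $\gamma'+\beta$, and the other simple roots are unchanged.

A neighbour of $\gamma_r$ outside the chain is now a neighbour of $\beta_r$. It is even by (B) and unique by (C). Call it $\gamma_{r+1}$. By (A), $2(\gamma_r,\gamma_{r+1})=-\gamma_{r+1}^2$. If $\gamma_{r+1}^2=\gamma_r^2$, lengthen the chain and repeat. If the chains on both sides of $\beta$ end without a change of length, the component is the distinguished diagram of $gl(m|n)$.

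Suppose instead that $\gamma_{r+1}^2\ne\gamma_r^2$, and reflect at $\beta_r$. Both $\gamma_r$ and $\beta_{r+1}$ are now simple, and
$$2(\gamma_r,\beta_{r+1})=\gamma_r^2-\gamma_{r+1}^2\ne0.$$
Rule (A) gives $\gamma_{r+1}^2=2\gamma_r^2$. A further neighbour of $\gamma_{r+1}$ would be a neighbour of $\beta_{r+1}$, which (B) and (C) forbid. So this even component is of type $C_{r+1}$.

Continue to reflect, at $\beta_{r+1}$, then at $\beta_{r+1}+\gamma_r$, and so on, until
$$\beta^*=\beta+2\gamma_1+\cdots+2\gamma_r+\gamma_{r+1}$$
is simple. If $\gamma'$ exists, then $(\gamma',\beta)=-(\gamma_1,\beta)$. The root $\gamma'+\beta$ is then orthogonal to all the roots used in these last reflections, so it is still simple. But $(\gamma'+\beta,\beta^*)=(\beta,\gamma_1)\ne0$, contrary to (B). Hence $\gamma'$ does not exist, and the component is the distinguished diagram of $osp(2|2r+2)$.

The original datum is related to the distinguished one by odd reflections, so it is of compact type. ∎

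## 9. Growth

The space $\mathcal O(P)_n$ is dual to the commutant of $\rho_P$ on $V^{\otimes n}$. Thus
$$\dim\mathcal O(P)_n=\sum_\pi m_P(\pi)^2, \tag{9.1}$$
where $m_P(\pi)$ is the multiplicity of the irreducible representation $\pi$.

**Lemma 4.** *For a triangular solution $P'$ of dimension $d$, $\dim\mathcal O(P')_n\le\binom{n+d^2-1}{n}$.*

**Proof.** Choose a homogeneous basis, with weights $\mu_i$. Order the generators $T_{ij}$ totally, refining the order of the numbers $\deg\mu_i-\deg\mu_j$. By (6.1), the defining relations express $T_{ij}T_{kl}$ as a nonzero multiple of $T_{kl}T_{ij}$, plus products that contain a generator strictly smaller than $T_{ij}$.

Use this with $T_{ij}$ the smaller of the two generators. Any monomial can then be reordered, modulo monomials whose exponent vectors are lexicographically larger. By descending induction, the ordered monomials span. ∎

**Proof of Theorem 1.** Theorems 5, 6 and 7 give the datum, the module and (2.4). The converse was proved in Section 7. It remains to bound $d=\dim M$. Every constituent of $M^{\otimes n}$ occurs in $V^{\otimes n}$. By Lemma 4 and (9.1), its multiplicity in $M^{\otimes n}$ is bounded by a polynomial in $n$. So $d^n$ is at most a polynomial times $N^n$, and $d\le N$. ∎

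**Proof of Theorem 2.** By (2.4), $m_P(\pi)$ is the trace of $g^{\otimes n}$ on the multiplicity space of $\pi$ in $M^{\otimes n}$. One of these spaces contains an eigenvector with eigenvalue $\|g\|^n$. By (9.1),
$$\dim\mathcal O(P)_n\ge\|g\|^{2n}.$$
The hypothesis gives $\|g\|\le1$. Since $\operatorname{Tr}g=N\ge\dim M$, we get $g=1$ and $\dim M=N$. Now (2.4) says that two $*$-representations have the same character, so they are unitarily equivalent. ∎

As a by-product, the quantum matrix algebra of a Hermitian solution either grows exponentially or grows no faster than a polynomial ring in $N^2$ variables.

These theorems describe a solution through its braid group representations. They do not list the matrices up to a change of basis in $V$; that finer problem contains the classification of all involutive set-theoretic solutions. We have also not determined which operators $g\ne1$ occur.
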